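\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
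\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The codimension three conjecture for stationary harmonic maps\\ from $\R^3$ to $S^2$ at multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jiang, Li and Yu have shown that a single line of bubbles can carry a singular set of codimension two in a stationary harmonic map, if the target metric is only smooth. We prove that this cannot happen for maps from a domain in $\R^3$ into the round $S^2$: the singular points of density less than $32\pi$, the density of a double line of bubbles, form a set of Hausdorff dimension zero. No minimality, stability or symmetry is assumed. The proof rests on a unique continuation theorem for the scale of the bubble. The case of higher multiplicity remains open.
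\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be open, with the Euclidean metric, and let $S^2\subset\R^3$ be the unit sphere. A map $u\in H^1(\Omega,S^2)$ is \emph{stationary harmonic} if, in the sense of distributions,
\begin{equation}\label{eq_hm}
\tau(u):=\Delta u+|\nabla u|^2u=0,\qquad \dive T[u]=0,\qquad T_{ij}[u]:=|\nabla u|^2\delta_{ij}-2\,\partial_iu\cdot\partial_ju .
\end{equation}
Its normalized energy and its density are
\[
\theta(x,r)=\frac1r\int_{B_r(x)}|\nabla u|^2,\qquad \theta(x)=\lim_{r\to0}\theta(x,r).
\]
By the theorem of Evans \cite{Ev}, extended to general targets by Bethuel \cite{Be}, $u$ is analytic outside the closed set $\Sing(u)=\{\theta>0\}$, and $\cH^1(\Sing(u))=0$. The codimension three conjecture, recorded for instance in \cite{NVe,JLY}, predicts that $\Sing(u)$ has Hausdorff dimension zero.

Stratification reduces the conjecture to one kind of point. Outside a countable set, a singular point has a blow-up in which the map becomes constant and the energy converges to $8\pi n$ times the length measure of a line. Such a point has density $16\pi n$, and we call $n$ its \emph{multiplicity}. Singular points of multiplicity one do occur \cite{HLP}. Their blow-up is invariant along a line, so stratification gives no bound below one for their dimension. We prove the conjectured bound for these points.

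\begin{theorem}\label{th_main}
Let $u:\Omega\to S^2$ be a stationary harmonic map. Then
\[
\dim_{\cH}\{x\in\Sing(u):\theta(x)<32\pi\}=0 .
\]
\end{theorem}

The theorem does not settle the whole conjecture for round targets. Points of multiplicity $n\geq2$, and domains of dimension greater than three, are not treated here.

The proof has three ingredients. The first is an estimate showing that the slices orthogonal to the line are much closer to being conformal than the map is to being translation invariant. The second is a system of differential relations for the size of the bubble, which gives $u$ a Taylor expansion of infinite order at a suitable singular point. The third is a Carleman estimate for sources concentrated near a line, which shows that this expansion converges. The two resulting theorems are stated in Section \ref{s_main}.

\subsection{Earlier work}

For energy minimizers the codimension three bound is due to Schoen and Uhlenbeck \cite{SU}. For stationary maps it was known under hypotheses that exclude bubbling: targets without harmonic spheres \cite{Lin}, or stable maps into $S^k$ with $k\geq3$ \cite{LW,LiX}. Naber and Valtorta proved that the strata defined by tangent maps are rectifiable, first for stationary maps \cite{NV} and then for approximate harmonic maps \cite{NVa}, where the equations \eqref{eq_hm} have a forcing term. The energy lost along a concentration set is a sum of energies of bubbles, by Lin and Rivi\`ere \cite{LR} for spheres and by Naber and Valtorta \cite{NVe} in general. As far as we know, no bound better than $\cH^1=0$ was available for the singular points of any given multiplicity of a general stationary map into $S^2$.

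Jiang, Li and Yu \cite{JLY} recently disproved the conjecture for smooth targets. They realize any compact null subset of a line as the singular set of a stationary harmonic map into $S^2\times\mathbb T^3$, with a metric $C^\infty$-close to the product metric. They make no assertion about round or analytic targets. The $S^2$ component of their map is a single line of bubbles, and it is an approximate harmonic map in the sense of \cite{NVa}, with a smooth forcing term. Theorem \ref{th_main} thus fails for approximate harmonic maps, and cannot follow from arguments that are stable under such perturbations.

For stationary integral varifolds in Euclidean space, the analogous dimension bound is the subject of \cite{OAI}. In that setting multiplicity one is covered by Allard's regularity theorem, whose analogue for harmonic maps is false by \cite{HLP}.

We borrow several ideas. Blowing up relative to a cylindrical solution follows Simon \cite{Si}. The use of a conserved tension along a curve goes back to Allard and Almgren \cite{AA}, and the selection of slices by a maximal function to Lin \cite{Lin}. The logarithmically large kinetic energy of a degree one bubble is familiar from wave maps \cite{RR}, and a related logarithmic gain appears in \cite{NVe}. Our Carleman estimate uses power weights with half-integer exponents, in the tradition of \cite{JK}, and norms modeled on those of Haberman and Tataru \cite{HT}.

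\subsection{A model for the bubble scale}

The following picture is only a guide and is not used in the proofs. Write $x=(z,t)\in\CC\times\R$. Near a point of multiplicity one, $u$ looks like a smooth map $P$ with a small bubble inserted in each slice. The bubble has a tail of the form $M(t)/z$ or $M(t)/\bar z$, according to its orientation. With $L\approx|\log|M||$, its moment of inertia is $I\approx L|M|^2$ and its kinetic energy is $K\approx L|M'|^2$. Its interaction with $P$ is $W=\re(\bar fM)$, where $f$ is essentially $\partial_{\bar z}P$ or $\partial_zP$ on the axis.

Stationarity gives $I''=4K+2W$ and shows that $K-W$ is almost conserved. At a point where zeros of $M$ accumulate, the conserved quantity should vanish. Then $W=K\geq0$, so $I$ is convex and the zeros cannot accumulate. This reasoning breaks down if $f$ vanishes to infinite order, which is what happens for smooth data. In the exact problem $P$ is not known to be analytic, because the tail of the bubble acts back on it. However, this action carries a negative power of $L$, and that is enough to prove analyticity.

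\section{Stationary harmonic maps into the sphere}

We write $z=x_1+ix_2$, $t=x_3$ and $D_r=\{|z|<r\}$. The \emph{axis} is the line $\{z=0\}$. In the target we put $e=(0,0,1)$ and identify $e^\perp$ with $\CC$, so that $e\times{}$ is multiplication by $i$. The projection of a vector $Y$ to $e^\perp$ is $Y^\perp$.

\subsection{Monotonicity and weak convergence}

The first equation in \eqref{eq_hm} is equivalent to $\dive(u\times\nabla u)=0$. The second gives
\begin{equation}\label{eq_mono}
\theta(x,r)-\theta(x)=2\int_{B_r(x)}\frac{|(y-x)\cdot\nabla u|^2}{|y-x|^3}\,dy .
\end{equation}
By $\epsilon$-regularity \cite{Ev}, there is $\epsilon_0>0$ such that if $\theta(x,2r)\leq\epsilon_0$, then $u$ is smooth on $B_r(x)$, with $|\nabla u|\leq1/r$ and corresponding bounds on all derivatives. A harmonic map $\CC\to S^2$ of finite energy is rational in $z$ or $\bar z$, and its energy is $8\pi|\deg|$. Those of energy $8\pi$ will be called \emph{bubbles}.

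\begin{lemma}\label{l_inv}
Let $u_j$ be stationary harmonic maps on a convex open set, with locally bounded energy and $\partial_tu_j\to0$ in $L^2_{loc}$. Along a subsequence, $u_j$ converges weakly to a smooth harmonic map $\omega(z)$, and
\[
|\nabla u_j|^2dx\rightharpoonup|\nabla\omega|^2dx+8\pi\sum_in_i\,\cH^1|_{\{z=z_i\}} ,
\]
where the sum is locally finite and the $n_i$ are positive integers. The convergence is smooth away from these lines.
\end{lemma}

\begin{proof}
The weak limit is weakly harmonic and independent of $t$, hence smooth by H\'elein's theorem. Testing $\dive T[u_j]=0$ with vertical fields shows that the limit measure is invariant in $t$. The defect measure is $1$-rectifiable \cite{Lin}, and its density is almost everywhere a finite sum of energies of harmonic spheres \cite{LR}. This gives the formula. The last assertion follows from $\epsilon$-regularity.
\end{proof}

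\begin{lemma}\label{l_split}
Suppose that $0\neq x_j\to0$ and $\theta(x_j)\to\theta(0)>0$, and let $r_j$ be comparable to $|x_j|$. After a rotation and along a subsequence, the maps $u_j=u(r_j\,\cdot)$ converge weakly to a constant, $\partial_tu_j\to0$ in $L^2_{loc}$, and the energy converges to $8\pi n\cH^1$ on the axis. In particular $\theta(0)=16\pi n$. Consequently $\theta$ is a multiple of $16\pi$ outside a countable set.
\end{lemma}

\begin{proof}
We have $\theta(x_j,Rr_j)\leq\theta(0)+C/R+o(1)$ for each large $R$. By \eqref{eq_mono}, both $x\cdot\nabla u_j$ and $(x-x_j/r_j)\cdot\nabla u_j$ tend to zero in $L^2_{loc}$. Subtract them and apply Lemma \ref{l_inv}. The map $\omega$ is smooth and homogeneous, so it is constant. The limit measure has constant normalized mass on balls about $0$, so the axis is the only line. Finally, the graph of $\theta$ has at most countably many isolated points.
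\end{proof}

\subsection{Rigidity of bubbles}

Put $z_+=z$, $z_-=\bar z$ and $\pi_\pm(z)=(2z_\mp,|z|^2-1)/(1+|z|^2)$. The bubbles of degree $\sigma=\pm1$ are the maps
\begin{equation}\label{eq_bubble}
\phi=O\,\pi_\sigma\Big(\frac{z-a}{\mu}\Big),\qquad O\in SO(3),\quad a\in\CC,\quad\mu>0,
\end{equation}
and $|\nabla\phi|^2=8\mu^2(\mu^2+|z-a|^2)^{-2}$.

\begin{theorem}[{\cite[Theorem 2.4]{BMS}}, see also \cite{To}]\label{th_bms}
If $w:\CC\to S^2$ has finite energy and degree $\pm1$, there is a bubble $\phi$ of the same degree with
$\int|\nabla(w-\phi)|^2\leq C\big(\int|\nabla w|^2-8\pi\big)$, where $C$ is universal.
\end{theorem}

\section{Main theorems}\label{s_main}

We measure the distance from $u$ to a smooth map in a norm for which a thin bubble on the axis is small:
\[
\|y\|_U^2=\int_U|y|^2+|\partial_ty|^2+|z|^2|\nabla y|^2,\qquad\|y\|_r=\|y(r\,\cdot)\|_{B_1}.
\]

\begin{definition}
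The map $u$ has a \emph{formal expansion} at $0$ if, after rotations of the domain and the target, there are $\R^3$-valued homogeneous polynomials $p_j$ of degree $j$ with the following properties: $p_0=e$; the formal series $\sum p_j$ has unit length and zero tension; and $\|u-\sum_{j<N}p_j\|_r=O(r^N)$ as $r\to0$, for every $N$.
\end{definition}

\begin{definition}
Let $S\subset\R^3$ and $x\in S$. Fix an integer $A\geq2$ and put $r_k=A^{-k}$. The scale $k$ is \emph{two-sided} if there are points $x^\pm\in S\cap B_{2r_k}(x)$ and a coordinate $i$ with $\pm(x^\pm-x)_i\geq r_{k+1}$. We say that $S$ is \emph{thick} at $x$ if, for some $A$ and $\lambda\in(0,1)$ and all large $n$, at least $\lambda n$ of the scales $0\leq k<n$ are two-sided.
\end{definition}

\begin{theorem}\label{th_exp}
If $\theta(0)=16\pi$ and the set $\{\theta=16\pi\}$ is thick at $0$, then $u$ has a formal expansion at $0$.
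\end{theorem}

\begin{theorem}[Unique continuation]\label{th_uc}
If $\theta(0)<32\pi$ and $u$ has a formal expansion at $0$, then $0$ is a regular point.
\end{theorem}

Together these say that $\{\theta=16\pi\}$ is nowhere thick, from which we will deduce Theorem \ref{th_main}. By monotonicity, that theorem has the following consequence.

\begin{corollary}
If $u:B_1\to S^2$ is stationary harmonic and $\int_{B_1}|\nabla u|^2<32\pi(1-\rho)$, then $\Sing(u)\cap B_\rho$ has Hausdorff dimension zero.
\end{corollary}

Sections \ref{s_adm}--\ref{s_limit} contain the local analysis that is common to Theorems \ref{th_exp} and \ref{th_uc}. The theorems are proved in Section \ref{s_proof}.

\section{A thin bubble on a smooth background}\label{s_adm}

\subsection{Admissible sequences}

\begin{definition}
Let $J$ be an open interval. An \emph{admissible sequence} on $D_4\times J$ consists of stationary harmonic maps $u$, smooth $S^2$-valued maps $P$ and positive numbers $\kappa\to0$ such that, on compact subsets,
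\begin{enumerate}
\item $P$ converges in $C^8$ to $e$, and $\tau(P)=o(\kappa)$ in $C^6$;
\item $\|u-P\|=O(\kappa)$;
\item $|\nabla u|^2dx$ converges to $8\pi\cH^1$ on the axis.
\end{enumerate}
\end{definition}

We omit the index of the sequence and pass to subsequences freely. Estimates are understood on compact subsets, and we put $L=|\log\kappa|$. For a distribution $F$ on $J$, we write $F=O_w(\epsilon)$ if $F=a+b'$ with $\|a\|_{L^1}+\|b\|_{L^1}=O(\epsilon)$, and we define $o_w$ likewise. These classes are preserved under multiplication by functions bounded in $C^1$. Fix a cutoff function $\eta(z)$, supported in $D_3$ and equal to $1$ on $D_2$.

Let $R=R(P)$ be the shortest rotation taking $e$ to $P$. Define
\[
w=R^{-1}u=e+v,\qquad R^{-1}\partial_iR=\alpha_i\times{},\qquad q_i=v\times\partial_iv,\qquad Z=\partial_tw .
\]
Then $Rv=u-P$, so $\|v\|=O(\kappa)$. Choose $\delta\to0$ slowly, so that $\delta\geq\kappa^{1/10}$ and $\|\alpha\|_{C^7}\leq\delta$ eventually on each compact set. The current
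\begin{equation}\label{eq_J}
\mathbf J_i=u\times\partial_iu-P\times\partial_iP=R\big[w\times\partial_iw+w\times(\alpha_i\times w)-e\times(\alpha_i\times e)\big]
\end{equation}
satisfies $\dive\mathbf J=-P\times\tau(P)$. Note that $w\times\partial_iw=e\times\partial_iv+q_i$, and that the other two terms in brackets add up to $O(|\alpha||v|)$.

The difference $y=u-P$ solves
\begin{equation}\label{eq_lin}
\Delta y+\big(\nabla(u+P)\cdot\nabla y\big)P+|\nabla u|^2y=-\tau(P).
\end{equation}
Wherever $u$ has smooth bounds, we regard this as a linear elliptic system for $y$.

\subsection{The dipole moment}

Near the axis we write the equation for $y$ as
\begin{equation}\label{eq_Sigma}
\Delta y=\cB y-\tau(P)+\Sigma,
\end{equation}
where
\[
\cB y=-2(\nabla P\cdot\nabla y)P-|\nabla P|^2y,\qquad\Sigma=-|\nabla y|^2u-2(\nabla P\cdot\nabla y)y .
\]
From $\dive(u\times\nabla u)=0$ and $P\cdot y=-|y|^2/2$ we get
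\[
P\times\Sigma=-\dive(y\times\nabla y)-y\times\tau(P),\qquad P\cdot\Sigma=-\tfrac12\Delta|y|^2-|\nabla P|^2|y|^2-y\cdot\tau(P).
\]
Hence, if $P$ is bounded in $C^2$ and $\varphi$ is a test function with $\|\varphi\|_{C^2}\leq1$,
\begin{equation}\label{eq_weak}
\int\Sigma\cdot\varphi=\int(y\times\partial_iy)\cdot\partial_i(P\times\varphi)+O\big(\|y\|_{L^2}^2+\|y\|_{L^2}\|\tau(P)\|_{L^2}\big).
\end{equation}

Let $\chi(z)=\chi_0(L^{-1}\log|z|)$, where the smooth function $\chi_0$ is fixed so that $\chi=1$ for $|z|\leq\kappa^{1/2}$ and $\chi=0$ for $|z|\geq\kappa^{1/4}$. For $k=1,2$ put
\[
M_k(t)=\int\eta\,q_k\,dz,\qquad m_k(t)=\frac{\sqrt L}{\kappa}\int(e\times v)\,\Delta(x_k\chi)\,dz .
\]
The next lemma concerns a single pair $(u,P)$. It is the source of the logarithmic gain.

\begin{lemma}\label{l_dipole}
Suppose that $J$ is bounded and that on $D_4\times J$ we have $\|P-e\|_{C^3}\leq1$, $|\tau(P)|\leq\kappa$ and $\|u-P\|\leq\kappa\leq1/100$. Then, with constants depending only on $|J|$,
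\begin{equation}\label{eq_Mm}
\|m_k\|_{H^1}\leq C,\qquad M_k=\kappa L^{-1/2}m_k+O_w(\kappa^{5/4}),
\end{equation}
and for all test functions $\varphi$ and $i=1,2,3$,
\begin{equation}\label{eq_gain}
\Big|\int(y\times\partial_iy)\cdot\varphi\Big|\leq C\kappa L^{-1/2}\|\varphi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\Delta(x_k\chi)|\leq C/(L|z|)$ on the annulus where it is supported. Its $L^2$ norm is therefore at most $CL^{-1/2}$, which bounds $m_k$.

Test the equation for $\dive\mathbf J$ with $x_k\chi\,R\varphi(t)$, where $\varphi$ is $\R^3$-valued. The terms in which a $z$-derivative falls on $x_k\chi$ give
\[
\int\varphi\cdot\Big[\sum_{i=1,2}q_i\,\partial_i(x_k\chi)-(e\times v)\Delta(x_k\chi)\Big].
\]
All remaining terms are $\varphi$ or $\varphi'$ times a quantity bounded by $C(|v|+|z||\nabla v|+\kappa)$ and supported in $|z|\leq\kappa^{1/4}$. They are $O_w(\kappa^{5/4})$. Since $\int|z||q|\leq C\kappa^2$, replacing $\partial_i(x_k\chi)$ by $\eta\delta_{ik}$ costs $O(\kappa^{3/2})$. This proves \eqref{eq_Mm}.

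For \eqref{eq_gain}, note that $y\times\partial_iy=Rq_i+O(|v|^2)$ and $\int|q_3|\leq C\kappa^2$. For $i=1,2$, replace $R^{-1}\varphi$ by $\eta$ times its value on the axis, at a cost $C\kappa^2\|\varphi\|_{C^1}$, and use \eqref{eq_Mm}.
\end{proof}

\subsection{Centering}

A direct computation gives
\[
|\nabla u|^2=|\nabla P|^2+2\,\partial_i\big(v\cdot(\alpha_i\times e)\big)+|\nabla v|^2+2\alpha_i\cdot q_i+U,
\]
where $U(x,v)=\sum_i|\alpha_i\times v|^2-|\nabla P|^2|v|^2-2Rv\cdot\tau(P)$. A domain variation of $w$ is the composition of a domain variation of $u$ with a smooth field of target rotations. It therefore preserves the energy to first order. With $T=T[v]$ we obtain, for each compactly supported vector field $X$,
\begin{equation}\label{eq_var}
\int T_{ij}\partial_iX^j+2\int\big(\alpha_i\dive X-\alpha_k\partial_kX^i+X^k\partial_k\alpha_i\big)\cdot q_i+\int\big(U\dive X+X\cdot\partial_xU\big)=0 .
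\end{equation}
Here $\partial_xU$ is taken at fixed $v$. Along an admissible sequence, $U$ and $\partial_xU$ are $o(\kappa^2)$ in $L^1$.

\begin{lemma}\label{l_center}
Along an admissible sequence, $(u-P)/\kappa$ converges weakly in $L^2$, and in $C^4$ away from the axis, to an $e^\perp$-valued function which is harmonic on all of $D_4\times J$. Moreover
\[
\mathbf c(t)=\frac1{8\pi\kappa}\int\eta\,z\,|\nabla v|^2\,dz
\]
converges in $L^1_{loc}$ to an affine function.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq_lin}, \eqref{eq_Sigma}, \eqref{eq_weak} and \eqref{eq_gain}. For the second, use $X=\varphi(t)\eta\,\partial_k$ and $X=\varphi(t)\eta x_k\partial_t$ in \eqref{eq_var}, with $k=1,2$. Since $\int|q|=O(\kappa)$,
\[
\Big(\int\eta T_{3k}\,dz\Big)'=o_w(\kappa),\qquad\Big(\int\eta x_kT_{33}\,dz\Big)'=\int\eta T_{3k}\,dz+o_w(\kappa).
\]
Both integrals are $O(\kappa)$ in $L^1$, and $T_{33}-|\nabla v|^2$ is $O(\kappa^2)$ in $L^1$. Thus $\mathbf c$ is precompact in $L^1_{loc}$ and $\mathbf c''\to0$.
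\end{proof}

We call the sequence \emph{centered} if both limits in Lemma \ref{l_center} vanish. In Sections \ref{s_slices} and \ref{s_limit} the sequence is assumed to be centered. In particular, $v=o(\kappa)$ in $C^4$ away from the axis.

\section{Almost conformality of the slices}\label{s_slices}

\subsection{Good slices}

Put
\[
K(t)=\int\eta|Z|^2dz,\qquad V(t)=\int\eta|\nabla_zv|^2dz-8\pi,\qquad I(t)=\int\eta|z|^2|\nabla v|^2dz .
\]
The function $\int\eta T_{33}[u]\,dz$ has derivative $o(1)$ and mean $8\pi+o(1)$. Hence, uniformly for almost every $t$,
\begin{equation}\label{eq_slab}
\int\eta|\nabla u|^2dz=8\pi+o(1)+2\int\eta|\partial_tu|^2dz .
\end{equation}

Let $\cG\subset J$ be the set of $t$ such that the slice $\overline{D_3}\times\{t\}$ contains no singular point, and the mean of $K$ on $(t-s,t+s)$ is at most $\delta$ for all $s<\min\{1,\operatorname{dist}(t,\partial J)/2\}$. We call these slices \emph{good}. By the maximal inequality, $\cG^c$ has measure $O(\kappa^2/\delta)$. By \eqref{eq_slab}, it carries energy $O(\kappa^2/\delta)$. Therefore
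\begin{equation}\label{eq_bad}
\delta\int_{\cG^c}\int\eta|q|\leq C\delta^{1/2}\kappa^2=o(\kappa^2).
\end{equation}

Fix a compact region and a small $\bar r>0$. Let $\fr(x)$ be the supremum of the radii $r\leq\bar r$ such that $u$ is smooth on $B_r(x)$ with $|\nabla u|\leq1/r$. This function is $1$-Lipschitz. If $\fr(x)<\rho\leq\bar r$, then $\theta(x,2\rho)>\epsilon_0$. A covering argument, with monotonicity in the first case and \eqref{eq_slab} in the second, gives
\begin{equation}\label{eq_vol}
|\{\fr<\rho\}\cap B_D(x)|\leq C\rho^2D,\qquad |\{z:\fr(z,t)<\rho\}|\leq C\rho^2\quad(t\in\cG).
\end{equation}

Let $x$ be a sequence of points in good slices with $\fr(x)\to0$, and rescale $w$ about $x$ by $\fr(x)$. Lemma \ref{l_inv} applies on $\R^3$. The limit measure is nonzero by $\epsilon$-regularity, and by \eqref{eq_slab} it has mass at most $8\pi$ per unit length. So there are two possibilities.
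\begin{enumerate}
\item[(B)] The convergence is smooth, the limit $\omega$ is a bubble, and the rescaled $\fr$ becomes comparable to $1+|z|$.
\item[(L)] The limit $\omega$ is constant, the energy concentrates on one vertical line, and the rescaled $\fr$ converges to the distance from that line.
\end{enumerate}

On a good slice, extend $\tilde w=(e+\eta v)/|e+\eta v|$ by $e$ to all of $\CC$. Its energy is at most $8\pi+o(1)$. At the point of the slice where $\fr$ is smallest, only (B) can occur, and that bubble takes up all but $o(1)$ of the energy. Thus $\tilde w$ has degree $\sigma(t)=\pm1$. We call $\sigma(t)$ the \emph{type} of the slice, and split $\cG=\cG_+\cup\cG_-$ accordingly. Set
\[
\Gamma=\partial_1w+\sigma\,w\times\partial_2w,\qquad\text{so that}\qquad|\Gamma|^2=|\nabla_zw|^2-2\sigma\,w\cdot(\partial_1w\times\partial_2w).
\]
Since $v=o(\kappa)$ in $C^1$ outside $D_2$, we have uniformly on $\cG$
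\begin{equation}\label{eq_V}
V=\int\eta|\Gamma|^2dz+o(\kappa^2)=\int|\nabla_z\tilde w|^2dz-8\pi+o(\kappa^2)=o(1).
\end{equation}
In particular, in case (B) the bubble always has degree $\sigma$.

\subsection{The conformality estimate}

\begin{proposition}\label{p_conf}
We have $\int_{\cG}\int\eta|\Gamma|^2=o(\kappa^2)$, and hence $\int_\cG|V|=o(\kappa^2)$.
\end{proposition}

We prove a pointwise inequality and then integrate it. Let $\psi$ be the derivative of a mollifier on $\R$, and let $\psi_s*{}$ denote convolution in $t$ with $s^{-1}\psi(t/s)$. On pairs $(y,s)$, with $y$ in a slightly larger compact region and $s\leq\bar r$, define the measure
\[
d\fm=\big(|Z|^2+|v|^2+\kappa^2\big)\,dy\,\delta_{\fr(y)}(ds)+|\psi_s*Z|^2\,dy\,\frac{ds}s .
\]
Its mass is $O(\kappa^2)$ by Plancherel's theorem. Put
\[
d(x;y,s)=|x-y|+\fr(x)+s,\qquad k(x;y,s)=\frac{\sqrt{\fr(x)s}}{d(x;y,s)} .
\]

\begin{lemma}\label{l_point}
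For each $\epsilon>0$ there is $r_\epsilon>0$ such that, far enough along the sequence, every point $x=(z,t)$ with $t\in\cG$ and $\fr(x)\leq r_\epsilon$ satisfies
\begin{equation}\label{eq_point}
\fr(x)^2|\Gamma(x)|^2\leq\epsilon\int_{D_2\times\{t\}}k(x;y,\fr(y))\,|\Gamma(y)|^2\,d\cH^2(y)+\epsilon\int\frac kd\,d\fm .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are points $x$ violating \eqref{eq_point} with $\rho=\fr(x)\to0$. Let $\nu=\rho|\Gamma(x)|$, and rescale about $x$ by $\rho$, keeping the same notation. By reflection we may assume that the slice, now $\{t=0\}$, has type $+$. For this proof we define $\Gamma$ with $\sigma=+1$ at all heights. We have $|\Gamma(0)|=\nu$, and both integrals in \eqref{eq_point} are $O(\nu^2)$. In the new units, the first density in $\fm$ is $|Z|^2+\rho^2|v|^2+\rho^2\kappa^2$, while $\alpha=O(\delta\rho)$ and $\tau(P)=o(\rho^2\kappa)$.

\emph{The linear limit.} Work on compact sets where $w\to\omega$ smoothly. There $Z$, $\rho v$ and $\rho\kappa$ are $O(\nu)$ in $L^2$, and \eqref{eq_lin} gives $\rho v=O(\nu)$ in $C^5$. Writing out $\tau(Rw)=0$ shows that $F=\tau(w)$ is a sum of terms of the form $O(\delta\rho)\nabla v$, $O(\delta\rho)v$ and $O(1)\tau(P)$. Hence $F=o(\nu)$ in $C^4$. Let $\nabla_i$ be the covariant derivative along $w$, and let $\mathcal J=w\times{}$. Then
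\begin{equation}\label{eq_dirac}
(\nabla_1-\mathcal J\nabla_2)\Gamma+\nabla_tZ=F,\qquad\nabla_t\Gamma=(\nabla_1+\mathcal J\nabla_2)Z .
\end{equation}
Differentiating $\tau(w)=F$ in $t$ gives an elliptic system for $Z$, so $Z=O(\nu)$ in $C^4$. The first equation in \eqref{eq_dirac} now gives $\Gamma=O(\nu)$ in $C^3$ on $\{t=0\}$, and the second propagates this bound in $t$. Thus $(Z,\Gamma)/\nu$ converges to a solution $(\sZ,\sG)$ of \eqref{eq_dirac} along $\omega$, with $F=0$ and $|\sG(0)|=1$.

The bounds on the two integrals, and interior estimates at scale $\fr$, give
\begin{equation}\label{eq_growth}
|\nabla^l\sZ(y)|\leq C_l(1+|y|)\,\fr(y)^{-7/4-l},\qquad\int_{\{t=0\}}\frac{\fr^{1/2}}{1+|z|}\,|\sG|^2<\infty .
\end{equation}
We will use the following fact. A nonnegative subharmonic function on $\R^3$ vanishes if it has polynomial growth and is at most $C|z|^{-3/4}(1+|t|/|z|)^2$ for large $|z|$. To see this, compare it on $D_a\times\R$ with $C'a^{-3/4}\cos(x_1/a)\cosh(t/a)$ and let $a\to\infty$.

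\emph{Case (B).} The bubble is holomorphic, so $[\nabla_1,\nabla_2]=-\frac12|\nabla\omega|^2\mathcal J$. Eliminating $\sZ$ from \eqref{eq_dirac} gives $\sum_i\nabla_i^2\sG=\frac12|\nabla\omega|^2\sG$. Hence $|\sG|$ is subharmonic. By \eqref{eq_growth} and the first equation in \eqref{eq_dirac}, $\sG(z,0)=O(|z|^{-3/4})$. Integrating the second equation in $t$ gives the bounds required by the fact above. So $\sG=0$, a contradiction.

\emph{Case (L).} Translate the line to the axis and identify $T_\omega S^2$ with $\CC$. Off the axis, $\sZ$ is harmonic and $2\partial_z\sG=-\partial_t\sZ$. By \eqref{eq_vol}, the integral of $|Z|+\rho|v|$ over a bounded part of $\{s\leq\fr\leq2s\}$ is at most $C\nu s^{3/4}$. Hence $\mathbf J_3/\nu\to i\sZ$ in $L^1_{loc}(\R^3)$.

Let $\varphi$ be a test function that is independent of $z$ near the axis. Testing the equation for $\dive\mathbf J$ with $\partial_t\varphi$ gives
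\[
\int\mathbf J_3\,\partial_t^2\varphi-\sum_{l=1,2}\int\partial_t\mathbf J_l\,\partial_l\varphi=o(\nu).
\]
By \eqref{eq_J}, $\partial_t\mathbf J_l/\nu\to i\partial_l\sZ$ off the axis. Thus $\int\sZ\Delta\varphi=0$, and the same holds for $\psi_s*\sZ$. By the second part of $\fm$, for almost every $s$ the function $\psi_s*\sZ$ is in $L^2_{loc}(\R^3)$, with polynomial growth. The allowed test functions are dense in $H^2$, as one sees by applying a logarithmic cutoff to $\varphi(z,t)-\varphi(0,t)$. So $\psi_s*\sZ$ is harmonic on $\R^3$. It vanishes by \eqref{eq_growth} and the fact above. Letting $s\to0$, we get $\partial_t\sZ=0$.

Now $\sG(\cdot,0)$ is antiholomorphic on $\CC\setminus\{0\}$, and \eqref{eq_growth} forces $\sG(z,0)=c/\bar z$. It remains to show that $c=0$. Since $w\times\partial_1w=\mathcal J\Gamma+\partial_2v$ and $w\times\partial_2w=\Gamma-\partial_1v$, an integration by parts gives
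\[
\sum_{l=1,2}\int\mathbf J_l\,\partial_l\eta\,dz=\int R\big(\mathcal J\Gamma\,\partial_1\eta+\Gamma\,\partial_2\eta\big)\,dz+o(\nu).
\]
The left side equals $\partial_t\int\eta\mathbf J_3\,dz+o(\nu)$. In the limit, $2\int\sG\,\partial_z\eta\,dz=\partial_t\int\eta\sZ\,dz=0$. The left side is continuous in $t$ and equals $-2\pi c$ at $t=0$. Thus $\sG(\cdot,0)=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_conf}]
Decompose according to the dyadic sizes $\rho$ of $\fr(x)$ and $D$ of $d$. By \eqref{eq_vol}, on a good slice and in space respectively,
\[
\int\frac{k}{\fr(x)^2}\,dz\leq C\sum_\rho\frac{\sqrt{\rho s}}{\rho+s}\leq C,\qquad\int\frac{k}{d\,\fr(x)^2}\,dx\leq C\sum_{D\geq s}\sum_{\rho\leq D}\frac{\sqrt{\rho s}}D\leq C .
\]
Divide \eqref{eq_point} by $\fr(x)^2$ and integrate. The set $\{\fr>r_\epsilon\}$ stays away from the axis, so $\Gamma=o(\kappa)$ on it. We obtain
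\[
\int_\cG\int\eta|\Gamma|^2\leq C\epsilon\int_\cG\int\eta|\Gamma|^2+C\epsilon\kappa^2+o(\kappa^2),
\]
with the same range of $t$ on both sides. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{The limit equations}\label{s_limit}

\subsection{The moment of inertia}

Define the complex-valued functions of $t$
\[
f_\pm=(\alpha_1^\perp\pm i\alpha_2^\perp)(0,t),\qquad M_\pm=M_1^\perp\pm iM_2^\perp,\qquad m_\pm=m_1\pm im_2,\qquad W_\pm=\overline{f_\pm}M_\pm,
\]
and put
\[
W=\re(W_++W_-),\qquad E=K-V-W,\qquad H=\int\eta\,Z\cdot(z\cdot\nabla_zv)\,dz .
\]
We call $f_\pm$ the \emph{forces}. They depend only on $P$, since $\alpha_k^\perp=iR^{-1}\partial_kP$.

Only one of the forces acts on a given slice. To see this, write $w=X+(1-h)e$ with $X\in e^\perp$. Then $q_k^\perp=-i(h\partial_kX-X\partial_kh)$. Taking the cross product of $v$ with the definition of $\Gamma$ gives
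\[
q_1=\sigma(h\partial_2X-X\partial_2h)-\sigma\,\partial_2h\,e+v\times\Gamma,
\]
and there is a similar formula for $q_2$. So on $\cG_\sigma$, both $q_1^\perp-i\sigma q_2^\perp$ and, up to a $z$-derivative of $h=|v|^2/2$, the components $e\cdot q_k$ are $O(|v||\Gamma|)$. With Proposition \ref{p_conf} and \eqref{eq_bad}, this gives
\begin{equation}\label{eq_onetype}
\delta\int|e\cdot M_k|=o(\kappa^2),\qquad\re W_\pm=(K-E)1_{\cG_\pm}+o(\kappa^2)\quad\text{in }L^1 .
\end{equation}

\begin{lemma}\label{l_laws}
We have
\begin{gather}
I'=-4H+o_w(\kappa^2),\qquad H'=-K-\tfrac12W+o_w(\kappa^2),\label{eq_virial}\\
E'=-\re\big(\overline{f_+'}M_++\overline{f_-'}M_-\big)+o_w(\kappa^2),\qquad\im W_\pm=O_w(\kappa^2).\label{eq_energy}
\end{gather}
\end{lemma}

\begin{proof}
Take $X=\varphi(t)\eta X_0$ in \eqref{eq_var}. The following terms are $o_w(\kappa^2)$: those containing $\nabla\eta$, $U$ or $q_3$; those in which $q_1$ or $q_2$ has a coefficient vanishing on the axis; and those containing $e\cdot M_k$. Also $\int\eta|z|^2|Z|^2=o(\kappa^2)$. For the remaining terms we use
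\[
2\sum_{k=1,2}\alpha_k^\perp\cdot M_k^\perp=W,\qquad2\big(\alpha_1^\perp\cdot M_2^\perp-\alpha_2^\perp\cdot M_1^\perp\big)=\im(W_+-W_-).
\]
The fields $X_0=|z|^2\partial_t$, $X_0=x_1\partial_1+x_2\partial_2$ and $X_0=\partial_t$ give the identities for $I'$, $H'$ and $E'$. The field $X_0=x_1\partial_2-x_2\partial_1$ gives $\im(W_+-W_-)=O_w(\kappa^2)$.

Finally, rotate $w$ about $e$ by an angle proportional to $\varphi\eta$. The first variation of $|\nabla v|^2$ is $2\partial_i(\varphi\eta)\,e\cdot q_i$, and that of $q_i$ is $\varphi\eta\,e\times q_i+O(|\nabla(\varphi\eta)||v|^2)$. This gives $\im(W_++W_-)=O_w(\kappa^2)$.
\end{proof}

Since $I$ and $H$ are $O(\kappa^2)$ in $L^1$, the first identity shows that $I/\kappa^2$ converges in $L^1_{loc}$ to a function $\sI$. By \eqref{eq_Mm}, $m_\pm$ converges locally uniformly to a continuous function $\sm_\pm$.

\begin{proposition}\label{p_zero}
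We have $\sm_+\sm_-=0$ and $\sI=(|\sm_+|^2+|\sm_-|^2)/4\pi$. If $\sm_\sigma(t_1)\neq0$, then eventually $u$ is smooth on a fixed neighborhood of $(0,t_1)$, and the good slices near $t_1$ have type $\sigma$. In particular, $\sI$ vanishes at every limit of singular points.
\end{proposition}

\begin{proof}
Let $\cG^*=\{t\in\cG:|V|+I\leq\kappa^{7/4}\}$. Its complement has measure $O(\kappa^{1/4})$. For $t\in\cG^*$, Theorem \ref{th_bms} and \eqref{eq_V} give a bubble $\phi$ as in \eqref{eq_bubble} such that $g=\tilde w-\phi$ satisfies $\|\nabla g\|_{L^2}^2\leq C|V|+o(\kappa^2)$. The bound on $I$ gives $|a|+\mu\leq C\kappa^{7/8}$.

Since $\tilde w$ and $\phi$ both have unit length, the mean of $g$ on the disc $|z-a|<\mu$ is $o(1)$. If $\mu\geq\kappa^2$, comparing means on $O(L)$ dyadic discs shows that $g$ has mean $o(1)$ at unit scale. Hence $Oe=e+o(1)$ in that case.

We now compute $m_\pm=i\kappa^{-1}\sqrt L\int v^\perp\Delta(z_\pm\chi)$. The contribution of $g$ is at most $C\kappa^{-1}\sqrt L\,\kappa^{7/8}\kappa^{1/4}=o(1)$. For $|z|\geq\kappa^{1/2}$, $\phi$ differs from $O(e+2\mu/z_\sigma)$ by at most $C\kappa^{7/4}|z|^{-2}$, and this error also contributes $o(1)$. The integral $\int z_\sigma^{-1}\Delta(z_\pm\chi)$ is $-4\pi$ if $\pm=\sigma$, and $0$ otherwise. As $m_\pm$ is bounded, we conclude that uniformly on $\cG^*$
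\begin{equation}\label{eq_mu}
|m_\sigma|=8\pi\mu\sqrt L/\kappa+o(1),\qquad m_{-\sigma}=o(1).
\end{equation}
This holds trivially when $\mu<\kappa^2$.

By Proposition \ref{p_conf}, outside a set of $t$ of measure $o(1)$ we have $\|\nabla g\|_{L^2}=o(\kappa)$. Computing with $\phi$ in place of $w$, we find that in measure
\[
\mathbf c=a/\kappa+o(1),\qquad I=8\pi|a|^2+16\pi\mu^2|\log\mu|+o(\kappa^2).
\]
The sequence is centered, so $a=o(\kappa)$ in measure. Together with \eqref{eq_mu}, this proves the first sentence.

Suppose that $\sm_\sigma(t_1)\neq0$, and that singular points $x=(z,t)$ converge to $(0,t_1)$. Choose $t'\in\cG^*$ with $|t-t'|\leq C\kappa^{1/4}$. Its bubble has scale $\mu$ comparable to $\kappa/\sqrt L$. For $|s-t|\leq\kappa^{1/4}$,
\[
\|w(\cdot,s)-w(\cdot,t')\|_{L^2}\leq C\kappa^{9/8}=o(\mu).
\]
So the rescalings of $w$ by $\mu$ about $(a,t)$ converge weakly to a bubble. Since $\kappa^2/\mu\to0$, Lemma \ref{l_inv} applies at this scale. The rescalings about the singular point $x$ must therefore concentrate on a line. Together, the bubble and the line have energy $16\pi$ per unit length in the slab $|s-t|<\mu$, contrary to \eqref{eq_slab}. Thus $u$ is smooth near $(0,t_1)$. The degree of $\tilde w$ is then constant near $t_1$, and equals $\sigma$ by \eqref{eq_mu}.
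\end{proof}

\subsection{Conservation of energy in the limit}

We now assume that, for each sign, one of the following holds on compact subsets of $J$.
\begin{enumerate}
\item[(F1)] $f_\pm=O(\kappa)$ in $C^2$. In this case we put $g_\pm=0$.
\item[(F2)] $f_\pm$ has no zeros, and $f_\pm'/f_\pm$ converges in $C^1$ to a real function $g_\pm\geq0$.
\end{enumerate}
In case (F2) the force may be arbitrarily large compared with $\kappa$.

\begin{proposition}\label{p_limit}
Let $\sK$ and $\sK_0\leq\sK$ be the limits of $K/\kappa^2$ and $K1_\cG/\kappa^2$ as measures. Then $E/\kappa^2$ converges in $L^1_{loc}$ to a function $\sE$ of locally bounded variation, $W/\kappa^2$ converges to a measure $\sW$, and
\begin{equation}\label{eq_limit}
\sI''=4\sK+2\sW,\qquad(\sI')^2\leq8\,\sI\,\sK_0,\qquad\sW=\sK_0-\sE,\qquad\sE'\leq\max\{g_+,g_-\}\max\{\sE,0\}.
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] On an interval where $\sm_\sigma\neq0$, the function $f_\sigma/(\kappa\sqrt L)$ has a finite limit $\sff$, and
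\[
|\sW|\leq C|\sff|\sqrt{\sI},\qquad\sE'=-g_\sigma\sW .
\]
\item[(b)] If $\sI=0$ and $\sW\geq0$ on $J$, then $\|u-P\|=o(\kappa)$ on compact subsets of $D_4\times J$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (F1), $\overline{f_\pm'}M_\pm=o_w(\kappa^2)$ by \eqref{eq_Mm}. In case (F2), $\im(f_\pm'/f_\pm)\im W_\pm=o_w(\kappa^2)$ by \eqref{eq_energy}. Combining \eqref{eq_energy} with \eqref{eq_onetype}, we find an absolutely continuous function $\tilde E$ such that, with errors in $L^1$,
\[
\tilde E=E+o(\kappa^2),\qquad\tilde E'=g\,(\tilde E-K)+o(\kappa^2),\qquad g=(g_++o(1))1_{\cG_+}+(g_-+o(1))1_{\cG_-}.
\]
Thus $\tilde E(t)=\tilde E(t_0)\exp(\int_{t_0}^tg)+O(\kappa^2)$. For a fixed test function $\varphi\geq0$, \eqref{eq_virial} gives $\int\varphi W=O(\kappa^2)$, and then \eqref{eq_onetype} gives $\int_\cG\varphi\tilde E=O(\kappa^2)$. Hence $\tilde E(t_0)=O(\kappa^2)$. It follows that $\tilde E/\kappa^2$ is bounded in $W^{1,1}_{loc}$ and $\re W_\pm/\kappa^2$ is bounded in $L^1_{loc}$. Passing to the limit gives the first, third and fourth relations in \eqref{eq_limit}.

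On good slices,
\[
|z\cdot\nabla_zv|^2\leq\tfrac12|z|^2|\nabla v|^2+C|z|^2|\nabla v||\Gamma| .
\]
Also $\int_{\cG^c}I=o(\kappa^2)$, because $I/\kappa^2$ converges in $L^1$. Hence $(\int\varphi H)^2\leq\frac12\int\varphi I\int_\cG\varphi K+o(\kappa^4)$ for $\varphi\geq0$. This gives the second relation.

For (a), we know that $W_\sigma=O_w(\kappa^2)$. By \eqref{eq_Mm}, $M_\sigma\sqrt L/\kappa=\sm_\sigma+o_w(1)$. In case (F2), $f_\sigma/|f_\sigma(t_0)|$ converges in $C^1$ to a function without zeros. If $|f_\sigma(t_0)|/(\kappa\sqrt L)$ were unbounded, these facts would give $\sm_\sigma=0$. So $\sff$ exists, and in case (F1) it is zero. By Proposition \ref{p_zero}, $\cG_{-\sigma}$ eventually misses each compact subinterval. Therefore $\sW=\re(\overline{\sff}\,\sm_\sigma)$ and $\sE'=g_\sigma(\sE-\sK_0)$.

For (b), the first relation gives $\sK=0$. Finally, $\int\eta|v|^2=-\int\eta\,v\cdot(z\cdot\nabla_zv)+o(\kappa^2)=o(\kappa^2)$.
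\end{proof}

\begin{remark}\label{r_sign}
We record two consequences of \eqref{eq_limit}. First, $\sE=\sK_0+2\sK-\frac12\sI''$, so smooth averages of $\sE$ are controlled by $\sK$ and $\sI$. Second, if $\sE\leq0$, then $\sW\geq\sK_0\geq0$ and $\sI$ is convex. In that case $\sI$ is constant on any interval as in (a) on which $\sff=0$.
\end{remark}

\subsection{A growth lemma}

\begin{lemma}\label{l_growth}
Consider an admissible sequence on $D_4\times\R$ whose harmonic limit is zero, and suppose that $\|u-P\|_\rho\leq C\kappa\rho^a$ for all $\rho\leq1$, where $a>0$. For each sign, assume either (F1), or $f_\pm=c_\pm t^{\gamma_\pm}(1+o(1))$, where the $c_\pm$ are nonzero constants depending on the index, the error is in $C^2_{loc}$, and $\gamma_\pm<2a$ is a fixed nonnegative integer.

Then the sequence is centered, $\sI(0)=0$, and $\sI$ is convex on each half-line. Moreover, one of the following holds.
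\begin{enumerate}
\item[(i)] $\sI=0$ and $\|u-P\|_1=o(\kappa)$.
\item[(ii)] For some sign $\sigma$ of the second kind, $c_\sigma=O(\kappa\sqrt L)$, and $|t|^{-p}\,\sI(t)$ is unbounded at infinity for every $p<2\gamma_\sigma+4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, the affine limit of $\mathbf c$ has mean absolute value $O(\rho^{1+a})$ on $(-\rho,\rho)$. So it vanishes, and the sequence is centered. Likewise $\sI(0)=0$.

By reflection it suffices to consider $J=(0,\infty)$, where $g_\pm$ is $\gamma_\pm/t$ or $0$. By Remark \ref{r_sign}, there are points $t\to0$ with $\sE(t)\leq Ct^{2a}$. Since $\gamma_\pm<2a$, the last relation in \eqref{eq_limit} and Gronwall's inequality give $\sE\leq0$. Thus $\sI$ is convex. If $\sI$ vanishes on both half-lines, then (i) follows from Proposition \ref{p_limit}(b), the convergence away from the axis, and the decay at the origin.

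Otherwise, say, $\{\sI>0\}\cap J=(t_1,\infty)$. On this ray one of the $\sm_\sigma$ has no zeros. By Remark \ref{r_sign}, $\sff$ is not zero, so $\sff=ct^\gamma$ with $\gamma=\gamma_\sigma$. From $(\sI')^2\leq8\sI\sW\leq Ct^\gamma\sI^{3/2}$ we get $\sI\leq Ct^{2\gamma+4}$.

Suppose that $\sI=O(t^p)$ at infinity, with $p<2\gamma+4$. Choose $q$ with $\max\{p-1,\gamma+1\}<q<2\gamma+3$. With integrals over $(t_1,\infty)$, put
\[
\mathcal I=\int\sI\,t^{-q-2},\qquad\mathcal K_0=\int\sK_0\,t^{-q},\qquad\mathcal W=\int\sW\,t^{-q}.
\]
Then $0<\mathcal I<\infty$. Integrating by parts in the first relation of \eqref{eq_limit} gives $q(q+1)\mathcal I\geq4\mathcal K_0+2\mathcal W$. Hardy's inequality for $\sqrt\sI$ and the second relation give $\mathcal K_0\geq(q+1)^2\mathcal I/8$. Finally,
\[
\sW-\sK_0=-\sE\geq\gamma\int_{t_1}^t\sW\,\frac{ds}s,\qquad\text{so}\qquad\mathcal W\geq\mathcal K_0+\frac{\gamma}{q-1}\mathcal W .
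\]
Combining the three inequalities,
\[
\frac q{q+1}\geq\frac12+\frac{q-1}{4(q-1-\gamma)} .
\]
The two sides are equal at $q=2\gamma+3$. The left side is strictly increasing in $q$ and the right side is nonincreasing. This contradicts $q<2\gamma+3$, and proves (ii).
\end{proof}

\section{Proof of the main theorems}\label{s_proof}

\subsection{Proof of Theorem \ref{th_exp}}

Let $A$ and $\lambda$ be as in the definition of thickness, and put $\epsilon=\lambda/8$ and $\beta=\lambda/4$. Define $\varpi_0=1$ and
\[
\varpi_{k+1}=\begin{cases}A^{-1/2}\varpi_k&\text{if $k$ is two-sided,}\\ A^{\epsilon}\varpi_k&\text{otherwise.}\end{cases}
\]
Then $r_k^{1/2}\leq\varpi_k\leq Cr_k^\beta$.

We will blow up at scales $r_k$ with $k\to\infty$. Along a subsequence, for each $l\geq1$ the scale $k-l$ is either eventually two-sided or eventually not. For a centered blow-up this gives a dichotomy.
\begin{enumerate}
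\item[(D1)] Infinitely many $l$ are two-sided. By Proposition \ref{p_zero}, $\sI$ then has arbitrarily large positive and negative zeros.
\item[(D2)] Finitely many $l$ are two-sided. Then $\lim_k\varpi_{k-l}/\varpi_k\leq CA^{-\epsilon l}$ for all $l$.
\end{enumerate}

\subsubsection{First step: the limiting line}

For a line $\ell$, not necessarily through $0$, let $\|\cdot\|_{r,\ell}$ be the norm $\|\cdot\|_r$ with $|z|$ and $\partial_t$ taken relative to $\ell$. Let $g_k$ be the infimum of $\|u-p\|_{r_k,\ell}$ over $p\in S^2$ and $\ell$. Then $0<g_{k+1}\leq Cg_k$. By Lemma \ref{l_split}, $g_k\to0$ along the two-sided scales.

Along any sequence of scales on which $g_k\to0$, Lemma \ref{l_inv} and $\theta(0)=16\pi$ show that the rescaled energy converges to $8\pi\cH^1$ on a line through $0$. Therefore, when $k$ is large and $g_k$ is small, almost optimal pairs $(p,\ell)$ at the scales $k$ and $k+1$ differ by at most $Cg_k$, with lengths measured in units of $r_k$. Conversely, moving the pair by $d$ changes the norm by at most $Cd$.

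We claim that $g_k\leq C\varpi_k$. Suppose not. There are arbitrarily large $i$ with $\varpi_k\leq\varpi_i$ for all $k\geq i$. These scales are two-sided, so $g_i\to0$. Let $k>i$ be the first index with $g_k/\varpi_k\geq g_i^{1/2}/\varpi_i$. Then $k-i\to\infty$, all of $g_i,\dots,g_k$ are $O(g_i^{1/2})$, and with $\kappa=g_k$,
\begin{equation}\label{eq_back}
g_{k-l}\leq\kappa\,\varpi_{k-l}/\varpi_k\leq\kappa A^{l/2}\qquad(0\leq l\leq k-i).
\end{equation}

Rescale by $r_k$, and take an almost optimal pair at that scale. Summing over scales gives $\|u-p\|_{\rho,\ell}\leq C\kappa\rho^{1/2}$ for $1\leq\rho\leq A^{k-i}$. After rigid motions we have an admissible sequence on $D_4\times\R$ with constant $P$. Its harmonic limit is defined on $\R^3$ and grows sublinearly, so it is constant. By Lemma \ref{l_center}, we can move $p$ and $\ell$ by $O(\kappa)$ so that the sequence is centered.

Now $f_\pm=0$ and $\sW=0$. The first two relations in \eqref{eq_limit} say that $\sqrt\sI$ is convex. Since $0$ is a singular point, $\sI(0)=0$. In case (D1) it follows that $\sI=0$. In case (D2), note that since $\mathbf c\to0$, moving $\ell$ by $O(\kappa)$ cannot decrease the limiting moment of inertia. So \eqref{eq_back} gives $\int_{-\rho}^\rho\sI\leq C\rho^{3-2\epsilon}$, and again $\sI=0$ by convexity. Proposition \ref{p_limit}(b) now gives $g_k=o(\kappa)$, a contradiction.

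The claim shows that the almost optimal pairs converge, and the limiting line passes through $0$. After rotations,
\begin{equation}\label{eq_first}
\|u-e\|_r=O(r^\beta).
\end{equation}
In particular, every blow-up of $u$ at $0$ satisfies the third condition of admissibility.

\subsubsection{Inductive step}

Let $\Pi(\zeta)=(2\zeta,1-|\zeta|^2)/(1+|\zeta|^2)$. This map is conformal and orientation preserving. So if $P=\Pi(\zeta)$, then $f_\pm$ equals $(\partial_1\pm i\partial_2)\zeta(0,t)$ times a nonvanishing smooth function of $\zeta(0,t)$.

Let $N\geq1$. Suppose that $\zeta$ is a complex-valued polynomial on $\R^3$ of degree at most $N-1$, with $\zeta(0)=0$, and
\[
\tau(\Pi(\zeta))=O(|x|^{N-2}),\qquad\|u-\Pi(\zeta)\|_r=O(r^{N-1+\beta}).
\]
For $N=1$ this is \eqref{eq_first}. We show that, after adding a homogeneous term of degree $N$ to $\zeta$, the same holds for $N+1$. Theorem \ref{th_exp} then follows by induction.

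The Laplacian is surjective on homogeneous polynomials. So we can first add a term of degree $N$ and obtain $\zeta_0$ such that $P_0=\Pi(\zeta_0)$ has tension $O(|x|^{N-1})$. For $N=1$ take $\zeta_0=0$.

\medskip
\emph{Decay up to order $N$.} Put $a=N-1+\beta/2$ and $b=N-\epsilon/2$. We claim that
\begin{equation}\label{eq_stepA}
\|u-P_0\|_r=O(r^b).
\end{equation}
If not, maximize $\|u-P_0\|_r/(r^b+sr^a)$ over small $r$, and let $s\to0$. The maximizing radii $r$ tend to zero, and $\kappa=\|u-P_0\|_r$ satisfies $r^b\leq\kappa\leq r^a$. After rescaling by $r$, we have $\|u-P_0\|_\rho\leq\kappa(\rho^a+\rho^b)$, and the tension is $O(r^{N+1})=o(\kappa)$. The harmonic limit vanishes, because $N-1<a<b<N$.

Each rescaled force is either $O(r^N)=O(\kappa)$, or of the form $cr^{\gamma+1}t^\gamma(1+o(1))$ with $c\neq0$ fixed and $\gamma\leq N-2$. In the second case $r^{\gamma+1}/(\kappa\sqrt L)\to\infty$. So (i) holds in Lemma \ref{l_growth}, contrary to the definition of $\kappa$.

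\medskip
\emph{Crossing the order $N$.} Now let $g_k$ be the minimum of $\|u-P_0-2h\|_{r_k}$ over complex homogeneous harmonic polynomials $h$ of degree $N$, attained at $h_k$. By \eqref{eq_stepA}, $g_k\leq Cr_k^b$ and $|h_k|\leq Cr_k^{-\epsilon/2}$. Also
\begin{equation}\label{eq_tele}
r_k^N|h_{k+1}-h_k|\leq Cg_k .
\end{equation}
It suffices to prove that $g_k\leq Cr_k^N\varpi_k$. Indeed, $h_k$ then converges to some $h$ with error $O(r_k^\beta)$, and $\zeta_0+h$ is the required polynomial.

Suppose that this bound fails. Maximize $g_k/(r_k^N\varpi_k+sr_k^{N-\epsilon})$ over $k$, and let $s\to0$. The maximizing indices tend to infinity. With $r=r_k$ and $\kappa=g_k$, we have $r^{N+1/2}\leq\kappa\leq Cr^b$, and
\[
g_{k+l}\leq\kappa A^{-l(N-\epsilon)},\qquad g_{k-l}\leq\kappa A^{lN}\varpi_{k-l}/\varpi_k\qquad(l\geq0).
\]
Let $P=\Pi(\zeta_0+h_k)$, and rescale by $r$. On compact sets, both $\tau(P)$ and $P-P_0-2h_k$ are $O(r^{N+1-2\epsilon})=o(\kappa)$, with all their derivatives. The latter function vanishes to order $N+1$ at $0$. Summing \eqref{eq_tele}, we obtain
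\[
\|u-P\|_\rho\leq C\kappa\rho^{N-\epsilon}\quad(\rho\leq1),\qquad\limsup\kappa^{-1}\|u-P\|_\rho\leq C\rho^{N+1/2}\quad(\rho\geq1).
\]
So the harmonic limit is homogeneous of degree $N$. We absorb it into $h_k$. This makes the limit zero and preserves all the bounds above.

Each force is now of one of three kinds. It is zero; or it has a fixed order $\gamma\leq N-2$ and is much larger than $\kappa\sqrt L$, as before; or it has the form $c_\pm t^{N-1}(1+o(1))$. Apply Lemma \ref{l_growth}. Alternative (i) contradicts $\kappa=g_k$, so (ii) holds with $\gamma_\sigma=N-1$.

In case (D1), convexity gives $\sI=0$, contrary to (ii). In case (D2), note that changing $h$ by $O(\kappa)$ in the rescaled units does not affect the part of the limit of $\kappa^{-2}|z|^2|\nabla(u-P)|^2$ that lies on the axis. Hence the bound on $g_{k-l}$ gives $\int_{-\rho}^\rho\sI\leq C\rho^{2N+3-2\epsilon}$. As $\sI$ is monotone on each half-line, $\sI=O(|t|^{2N+2-2\epsilon})$. This too contradicts (ii), and Theorem \ref{th_exp} is proved.\hfill$\square$

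\subsection{A Carleman estimate for sources near a line}

Write $x=e^s\omega$ with $(s,\omega)\in\R\times S^2$. Decompose functions on this cylinder according to the frequency $\xi$ in $s$ and the degree $\ell$ of spherical harmonics. For a large integer $N$, let $H^m_N$ be the Sobolev space with multiplier $\langle\xi,\ell\rangle^m$, where $\langle\xi,\ell\rangle^2=1+(\xi^2+\ell^2)/N^2$. For an integer $j\in[N,2N]$, the operator $|x|^{5/2-j}\Delta|x|^{j-1/2}$ is the multiplier
\[
Q_j=\big(i\xi+j-\tfrac12-\ell\big)\big(i\xi+j+\tfrac12+\ell\big).
\]
Put $\|F\|_{X_j}=\||Q_j|^{1/2}F\|_{H_N^{-4}}$. A \emph{cap cutoff} is a function $\varrho(\omega)$ supported in at most two spherical caps of radius $C/N$, with $|\nabla^l\varrho|\leq C_lN^l$.

\begin{lemma}\label{l_carl}
For every cap cutoff $\varrho$,
\begin{equation}\label{eq_carl1}
N^{1/2}\|F\|_{H_N^{-4}}+\frac N{\sqrt{\log N}}\|\varrho F\|_{H_N^{-4}}\leq C\|F\|_{X_j}.
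\end{equation}
If $F\in L^2$ and $Q_jF=\varrho S_1+S_2$, then
\begin{equation}\label{eq_carl2}
\|F\|_{X_j}\leq C\frac{\sqrt{\log N}}N\|S_1\|_{H_N^{-4}}+CN^{-1/2}\|S_2\|_{H_N^{-5}} .
\end{equation}
\end{lemma}

\begin{proof}
We have $|Q_j|\geq cN\langle\xi,\ell\rangle^2$. By duality, it therefore suffices to show that for $m=\pm4$
\[
\|\varrho F\|_{H_N^m}\leq CN^{-1}\sqrt{\log N}\,\||Q_j|^{1/2}F\|_{H_N^m}.
\]
For the part of $F$ with $\xi^2+\ell^2\geq16N^2$ this is clear, since there $|Q_j|\geq cN^2$ and $\varrho$ is a bounded multiplier on $H_N^m$.

For the other part, recall that a spherical harmonic of degree $\ell$ has supremum at most $C\sqrt{\ell+1}$ times its $L^2$ norm. Since $|Q_j|\geq N|j-\frac12-\ell|$, Cauchy--Schwarz gives
\[
\int\sup_\omega|F|^2\,ds\leq C\sum_{\ell\leq4N}\frac{\ell+1}{N|j-\frac12-\ell|}\;\||Q_j|^{1/2}F\|_{L^2}^2\leq C\log N\,\||Q_j|^{1/2}F\|_{L^2}^2 .
\]
The caps have area $O(N^{-2})$, so this bounds $\varrho F$ in $L^2$. The same argument applies after $N^{-1}\partial_s$ or $N^{-1}$ times a rotation field has acted on $F$, because these operators preserve the decomposition and are bounded on this part. This gives the bound in $H_N^4$.
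\end{proof}

\subsection{Proof of Theorem \ref{th_uc}}

Suppose that $0$ is singular. Since $\|u-e\|_r\to0$, Lemma \ref{l_inv} gives $\theta(0)=16\pi$. Put $T_N=\sum_{j<N}p_j$ and $P_N=T_N/|T_N|$. The formal series defines two formal forces. Let $\gamma$ be the largest order of vanishing among those that are not identically zero, with $\gamma=0$ if both are zero. Put $j_0=8(\gamma+1)$.

For a homogeneous polynomial $p$ of degree $j$, write $|p|$ for its supremum on $B_1$, and recall Kellogg's inequality $|\nabla p|\leq j|p|$. For $r<1$ define the weights
\[
\Lambda_j=r^{-\min\{j,j_0\}/2}\,e^{\sqrt j}.
\]
They satisfy $\Lambda_{i+j}\leq\Lambda_i\Lambda_j$. We say that $\mathbf H(N,r)$ holds if the rescaled map $u(r\,\cdot)$ and its expansion satisfy
\[
|p_j|\leq\frac1{100j^2\Lambda_j}\quad(1\leq j<N),\qquad\|u-P_N\|_\rho\leq\frac{\rho^{N-1/2}}{\Lambda_N}\quad(\rho\leq1).
\]
For $N>j_0$, this property persists when $r$ is decreased, and it holds for $r$ small enough depending on $N$.

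\begin{proposition}\label{p_step}
There are $N_0$, $r_0$ and $C$ with the following property. Let $N\geq N_0$, $r\leq r_0$ and $N'=\lceil3N/2\rceil$, and assume $\mathbf H(N,r)$. For the map $u(r\,\cdot)$, put $\epsilon=1/\Lambda_N$ and $\Theta=\max_{N\leq j<N'}|p_j|$. If $\Theta\leq\epsilon^{3/4}$, then
\[
\Theta\leq N^C\epsilon,\qquad\|u-P_{N'}\|_\rho\leq N^C\epsilon\,\rho^{N'-1/2}\quad(\rho\leq e^{-60/N}).
\]
\end{proposition}

Let us first deduce the theorem. As a function of the radius, $\Theta/\epsilon^{3/4}$ is continuous and tends to zero at $0$. If $N_0$ is large, the proposition shows that it never equals $1$ on $(0,r]$. So the hypothesis on $\Theta$ follows from $\mathbf H(N,r)$.

Replacing $r$ by $re^{-1/\sqrt N}$ improves both conclusions by a factor $e^{-\sqrt N}$. Since $\sqrt{N'}<1.3\sqrt N$, we see that $\mathbf H(N,r)$ implies $\mathbf H(N',re^{-1/\sqrt N})$. The losses in the radius are summable along the resulting sequence of degrees. Hence $\mathbf H(N,r_\infty)$ holds for one $r_\infty>0$ and infinitely many $N$. Then $\sum p_j$ converges near $0$ and equals $u$ there. This contradicts $\theta(0)>0$ and proves Theorem \ref{th_uc}.

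It remains to prove Proposition \ref{p_step}. We work with $u(r\,\cdot)$ on $B_1$, and write
\[
P=P_N,\qquad P'=P_{N'},\qquad y=u-P,\qquad\cE=\Theta+N^{C_0}\epsilon,
\]
where $C_0$ is a large universal constant. Powers of $N$ are harmless in front of $\epsilon$, but must be avoided in front of $\Theta$.

\subsubsection{Truncation errors}

The series $\sum a_j$ with $\sum\Lambda_j|a_j|<\infty$ form a Banach algebra, in which $T_N-e$ is small. So $P$, and the other analytic functions of $T_N$ that we use, are bounded in this algebra. Let $y_j$, $j\geq N$, be the terms of the formal expansion of $y$. Then $|y_j-p_j|\leq C\epsilon$. The tension $\tau(P)$ vanishes to order $N-2$, and the norms of its homogeneous terms have sum at most $N^C\epsilon$.

We claim that, for $|x|\leq1$ and $l\leq6$,
\begin{equation}\label{eq_trunc}
\Big(\frac{|x|}N\Big)^l\Big|\nabla^l\Big(P'-P-\sum_{j<N'}y_j\Big)\Big|+\Big(\frac{|x|}N\Big)^{l+2}|\nabla^l\tau(P')|\leq C\cE|x|^{N'} .
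\end{equation}
Moreover, if a formal force vanishes identically, then the corresponding force of $P'$ satisfies $(|t|/N)^{l+1}|f^{(l)}|\leq C\cE|t|^{N'}$.

Indeed, each of these quantities, multiplied by the indicated power of $|x|$, is the tail of degree at least $N'$ of an analytic expression in $T_N$ and $T_{N'}$. Expand it in powers of $T_{N'}-T_N$. The tail of the constant term is at most $N^C\epsilon$. The quadratic and higher terms contribute at most $N^C\Theta^2\leq\epsilon$. In the linear term, a coefficient of degree $a$ reaches the tail from at most $a$ of the $p_j$, and each derivative costs at most $CN(1+a)$. The coefficients decay like $e^{-\sqrt a}$, so the sum is at most $C\Theta$.

If instead a formal force has finite order $\gamma_\pm\leq\gamma$, then the force of $P'$ satisfies
\begin{equation}\label{eq_force}
f_\pm=c\,r^{\gamma_\pm+1}t^{\gamma_\pm}(1+O(r))\qquad\text{on }[-1,1],
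\end{equation}
with $c\neq0$ fixed, and with the error in $C^2$, uniformly in $N$. This is because its terms of degree $i<j_0$ are fixed multiples of $r^{i+1}t^i$, while the rest is $O(r^{j_0/2}+N^C\epsilon^{3/4})=O(r^{3(\gamma+1)})$.

\subsubsection{Covering the axis}

For $n\geq20$ let $t_n=\pm e^{-n/N}$ and $s_n=|t_n|/N$. Sums over $n$ include both signs. Let
\[
U_n=D_{4s_n}\times(t_n-4s_n,t_n+4s_n),
\]
and let $U_n^*\subset B_1$ be the concentric cylinder of twice the size. Norms on these cylinders are always taken after rescaling by $s_n$. Let $\kappa_n$ be the norm $\|u-P'\|$ on $U_n$, and put
\[
a_n=|t_n|^{1/2-N'}\kappa_n,\qquad\cK^2=\frac1N\sum_na_n^2 .
\]
The sum is finite because $u$ has a formal expansion. The hypotheses give
\begin{equation}\label{eq_apriori}
\kappa_n\leq N^C\epsilon^{3/4}|t_n|^{N-1/2}.
\end{equation}
They also show, by $\epsilon$-regularity, that $u$ has smooth bounds at scale $|x|/N$ where $|z|\geq|x|/N$ and $|x|\leq e^{-10/N}$. Our aim is to prove that $\cK\leq N^C\epsilon$.

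\subsubsection{The field generated by the bubble}

Let $\chi_1$ be a radial cutoff at scale $1/N$, equal to $1$ for $|x|\leq e^{-30/N}$ and to $0$ for $|x|\geq e^{-25/N}$. For integers $j\leq N'$ define, on all of $\R^3\setminus\{0\}$,
\[
Y_j=\chi_1y-\sum_{N\leq i<j}y_i,\qquad F_j=|x|^{1/2-j}Y_j .
\]
Each $F_j$ belongs to $L^2(\R\times S^2)$, and $\|F_j\|_{L^2}\leq C\epsilon$ for $j<N$.

Expand the operator in \eqref{eq_Sigma} as $\cB=\sum_{a\geq1}\cB_a$, where $|x|^2\cB_a$ raises homogeneity by $a$. The coefficients of $\cB_a$ have norm at most $Cr^{1/2}a^2e^{-\sqrt a}$. The term $\Sigma$ is quadratic in $y$, so for $i<N'$ the formal equation reads
\begin{equation}\label{eq_formal}
\Delta y_i=\sum_a\cB_ay_{i-a}-\tau(P)_{i-2},
\end{equation}
where $\tau(P)_i$ is the term of degree $i$. Consequently
\[
\Delta Y_j=\sum_a\cB_aY_{j-a}+\chi_1\Sigma+[\Delta-\cB,\chi_1]y-\Big(\chi_1\tau(P)-\sum_{i<j-2}\tau(P)_i\Big).
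\]
Let $N\leq j\leq N'$. We multiply by $|x|^{5/2-j}$ and estimate the terms on the right.

The first sum has norm at most $Cr^{1/2}N\max_{i<j}\|F_i\|_{H_N^{-4}}$ in $H_N^{-5}$. The last two terms have norm at most $N^C\epsilon$. Split $\chi_1\Sigma$ with a cap cutoff that equals $1$ for $|z|\leq|x|/N$ and vanishes for $|z|\geq2|x|/N$. By $\mathbf H(N,r)$, the part away from the axis has norm at most $N^C\epsilon^2$ in $L^1(\R\times S^2)$, and hence in $H_N^{-5}$.

For the part near the axis, apply \eqref{eq_weak} on $U_n$. In the main term, replace $y$ by $u-P'$. The difference $P'-P$ is smooth, so after an integration by parts all errors are at most $N^C\epsilon^{3/2}|t_n|^{2N-1}$. Now apply \eqref{eq_gain} to the pair $(u,P')$, with $\kappa=C(\kappa_n+\cE|t_n|^{N'})$. This is allowed by \eqref{eq_trunc}, and \eqref{eq_apriori} gives $L\geq\sqrt N/2$. Since $H^4\subset C^2$, we get
\[
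\|s_n^2\Sigma\|_{H^{-4}(U_n)}\leq CN^{-1/4}\big(\kappa_n+\cE|t_n|^{N'}\big).
\]
On $\R\times S^2$ the sets $U_n$ have volume comparable to $N^{-3}$ and bounded overlap. On each of them the weight $|x|^{-j}$ is comparable to $|t_n|^{-j}$, with bounded rescaled derivatives. So this part of the source has norm at most $CN^{3/4}(\cK+\cE)$ in $H_N^{-4}$.

Let $\cX=\max_{N\leq j\leq N'}\|F_j\|_{X_j}$. Lemma \ref{l_carl} shows that $\cX$ is finite, and that
\begin{equation}\label{eq_X}
\cX\leq CN^{-1/4}\sqrt{\log N}\,(\cK+\cE)+Cr^{1/2}\cX+N^C\epsilon .
\end{equation}

This also controls the Taylor coefficients. We have $y_j(\omega)=e^{-s/2}F_j-e^{s/2}F_{j+1}$. By Kellogg's inequality, some component of $y_j$ is at least $c|y_j|$ in absolute value, with a fixed sign, on a cap of radius $c/N$. Integrate against a cutoff of this cap times a fixed bump function of $s$. This test function has norm $O(1/N)$ in $H_N^4$, so \eqref{eq_carl1} gives $|y_j|\leq C\sqrt{\log N}\,\cX$. Hence $\cE\leq C\sqrt{\log N}\,\cX+N^C\epsilon$.

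Finally, define
\[
b_n=|t_n|^{1/2-N'}\big(\|Y_{N'}\|_{H^{-4}(U_n^*)}+\cE|t_n|^{N'}\big),\qquad\cF^2=\frac1N\sum_nb_n^2 .
\]
By \eqref{eq_carl1}, $\cF\leq C\sqrt{\log N}\,\cX+C\cE$. For $r$ small and $N$ large we can absorb $\cX$ and $\cE$ in \eqref{eq_X}, and we obtain
\begin{equation}\label{eq_field}
\cF+\cX+\cE\leq CN^{-1/4}\log N\;\cK+N^C\epsilon .
\end{equation}

We will also need that
\begin{equation}\label{eq_outer}
a_n\leq Cb_n\qquad\text{for }20\leq n<50 .
\end{equation}
To prove it, put $Y=\sum_{i<N'}y_i=\chi_1y-Y_{N'}$. By \eqref{eq_formal}, $|\Delta y_i|\leq CN\cE$, so $N^{-2}|\Delta Y|\leq C\cE$ on $B_1$. Interior estimates give $\|Y\|_{C^1(U_n)}\leq Cb_n$. By \eqref{eq_trunc}, $u-P'=y-Y+O(\cE)$, and \eqref{eq_outer} follows.

\subsubsection{The bubble is controlled by the field}

We claim that, for $N_0$ large and $r_0$ small,
\begin{equation}\label{eq_cauchy}
\cK\leq N^{1/8}\cF .
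\end{equation}
Otherwise there is a sequence of counterexamples with $N\to\infty$ and $r\to0$. Summing over $n$ shows that some $n$ has $a_n>0$ and
\begin{equation}\label{eq_select}
\sum_le^{-|l-n|}\big(a_l^2+N^{1/4}b_l^2\big)\leq Ca_n^2 ,
\end{equation}
where the sum is over the cylinders on the same side of $0$. We may assume that $t_n>0$. By \eqref{eq_outer}, $n\geq50$.

Rescale about $(0,t_n)$ by $s_n$, and put $\kappa=\kappa_n$. We check that $(u,P',\kappa)$ is a centered admissible sequence on $D_4\times(-\infty,6)$.

The cylinder $U_{n+l}$ converges to $D_4\times(-l-4,-l+4)$. Since $N'-\frac12\geq N$, \eqref{eq_select} gives
\begin{equation}\label{eq_decay}
\kappa_{n+l}\leq Ce^{-l/2}\kappa\qquad(l\geq-5).
\end{equation}
For fixed $l$ it also gives $b_{n+l}=o(a_n)$. By \eqref{eq_trunc}, it follows that $\tau(P')=o(\kappa)$ and that $u-P'=o(\kappa)$ in $H^{-4}(U_{n+l}^*)$. So the harmonic limit is zero.

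To check the multiplicity, return to $B_1$ and consider the balls $B_s((0,t))$ with $s\geq|t|/N$ and $|t|+2s\leq1$. By $\mathbf H(N,r)$, the rescaled norm of $u-e$ on the doubled balls tends to zero uniformly. By Lemma \ref{l_inv}, their normalized energies are uniformly close to multiples of $16\pi$. This family of balls is connected and contains those centered at $0$. Hence all these normalized energies tend to $16\pi$, and the sequence is admissible. By \eqref{eq_decay}, the affine limit of $\mathbf c$ tends to zero at $-\infty$. So the sequence is centered.

A force whose formal series vanishes is $o(\kappa)$, by the statement following \eqref{eq_trunc}, so it satisfies (F1). Any other force satisfies (F2) with $g_\pm=0$, by \eqref{eq_force}. In the new units its size is at least $c(r|t_n|)^{\gamma+1}/N$, which exceeds $\kappa^{1/2}$ by \eqref{eq_apriori}.

Now apply Proposition \ref{p_limit}. The function $\sE$ is nonincreasing. By Remark \ref{r_sign} and \eqref{eq_decay}, its averages tend to zero at $-\infty$. Hence $\sE\leq0$, and $\sI$ is convex and tends to zero at $-\infty$. On an interval where $\sm_\sigma\neq0$, part (a) rules out $|f_\sigma|\geq\kappa^{1/2}$. So $\sff=0$ there, and $\sI$ is constant there by Remark \ref{r_sign}. It follows that $\sI=0$.

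By part (b), $\|u-P'\|=o(\kappa)$ on $D_3\times(-4,4)$. On the rest of $U_n$ the same holds by \eqref{eq_lin} and the bound in $H^{-4}(U_n^*)$. Thus $\kappa=o(\kappa)$, which is absurd. This proves \eqref{eq_cauchy}.

\subsubsection{End of the proof of Proposition \ref{p_step}}

Since $N^{1/8}N^{-1/4}\log N\to0$, the estimates \eqref{eq_field} and \eqref{eq_cauchy} give
\[
\cK+\cX+\cE\leq N^C\epsilon .
\]
This bounds $\Theta$, and gives $\kappa_n\leq N^C\epsilon|t_n|^{N'-1/2}$ on each $U_n$. Cover the rest of the ball $|x|\leq e^{-60/N}$ by balls of radius comparable to $|x|/N$. On each of them, \eqref{eq_carl1} and \eqref{eq_trunc} bound the rescaled $H^{-4}$ norm of $u-P'$ by $N^C\epsilon|x|^{N'-1/2}$. By \eqref{eq_lin}, the same bound holds in $C^1$. Summing over the cylinders and balls gives the estimate for $\|u-P'\|_\rho$.\hfill$\square$

\subsection{Proof of Theorem \ref{th_main}}

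By Lemma \ref{l_split}, the set in the theorem differs from $S=\{\theta=16\pi\}$ by a countable set. By Theorems \ref{th_exp} and \ref{th_uc}, $S$ is not thick at any of its points. We show that this forces $\dim_\cH S=0$.

Fix $A$ and $\lambda$, and consider the $A$-adic cubes inside a unit cube. Each child of a cube is labeled by three indices in $\{1,\dots,A\}$. Consider only the children that meet $S$. Call such a child \emph{extreme} if, in each coordinate, its index is one of the two smallest or two largest that occur. There are at most $64$ extreme children. If $x\in S$ lies in a child that is not extreme, and the parent has side $r_k$, then the scale $k$ is two-sided at $x$.

It follows that the points of $S$ having fewer than $\lambda n$ two-sided scales among the first $n$ are covered by at most $2^n64^nA^{3\lambda n}$ cubes of side $A^{-n}$. Every point of $S$ has this property for infinitely many $n$. Therefore
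\[
\dim_\cH S\leq3\lambda+\frac{\log128}{\log A}.
\]
Letting $\lambda\to0$ and $A\to\infty$ completes the proof.\hfill$\square$

\begin{remark}
The main obstacle at higher multiplicity is Proposition \ref{p_conf}. A slice may then contain bubbles of both orientations, and we expect their interaction energy to be comparable to $K$. To get convexity of $\sI$ in the same way, one would need a sign for the average of this interaction. We have not proved such an inequality.
\end{remark}

\end{document}
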